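\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\T{\mathbf T}\def\Z{\mathbf Z}\def\A{\mathcal A}\def\E{\mathcal E}
\def\B{\mathcal B}\def\I{\mathcal I}\def\G{\mathcal G}\def\S{\mathcal S}
\def\ee{\mathfrak e}\def\sa{\mathsf a}\def\bb{\mathsf b}
\def\sF{\mathsf F}\def\sX{\mathsf X}\def\sY{\mathsf Y}
\def\sg{\mathsf g}\def\sh{\mathsf h}\def\ff{\mathsf f}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}

\begin{document}

\title[The wave-map equation in subextremal Kerr spaces]{On the global stability of the wave-map equation in subextremal Kerr spaces without symmetry assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Ernst potential of the axial Killing field of a Kerr space $\mathcal K(M,a)$ is a stationary wave map into the hyperbolic plane. Ionescu and Klainerman conjectured that it is stable under axially symmetric perturbations, and proved energy and integrated decay estimates for axially symmetric solutions of the linearized system when $|a|\ll M$. We prove such estimates for all $|a|<M$ and with no symmetry assumption. We then prove nonlinear asymptotic stability in the same generality. The main step is to exclude superradiant modes for a coupled system whose radial and angular variables we cannot separate.
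\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The stability of the Kerr family has been studied both directly and through model problems. The following results form the background of this paper.
\begin{enumerate}
\item For the Einstein vacuum equations, proofs of nonlinear stability in the whole range $|a|<M$ were recently given by Hintz \cite{H1} and Szeftel \cite{Sz}.
\item For the scalar wave equation, boundedness and decay in this range are due to Dafermos, Rodnianski and Shlapentokh-Rothman \cite{DRS}, who use the mode stability theorems of \cite{Wh,SR}. A physical space proof was found by He and Klainerman \cite{HK}. New approaches to mode stability appear in \cite{H2,PV}.
\item For the wave map model described below, Ionescu and Klainerman \cite{IK} proved linear estimates and Stogin \cite{St} proved nonlinear stability. Both works assume $|a|\ll M$ and axial symmetry.
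\end{enumerate}
We remove both assumptions in (3). Without axial symmetry the model is not a reduction of the Einstein equations, and the results in (1) do not apply to it.

\subsection{The model problem}
In Boyer--Lindquist coordinates let $s=\sin\theta$, $c=\cos\theta$, and
\begin{gather*}
\kappa=\sqrt{M^2-a^2},\qquad r_\pm=M\pm\kappa,\qquad x=r-M,\qquad \varpi=r^2+a^2,\\
\Delta=x^2-\kappa^2,\qquad q^2=r^2+a^2c^2,\qquad \Sigma^2=\varpi^2-a^2s^2\Delta .
\end{gather*}
We may assume $a\ge0$. The Killing fields are $\T=\partial_t$ and $\Z=\partial_\varphi$, and a dot between two $1$-forms denotes the complex bilinear extension of the inverse metric. Wave maps into $\mathbb H^2=\{\Re\Phi>0\}$ solve
\begin{equation}\label{WM}
(\Re\Phi)\,\square\Phi=d\Phi\cdot d\Phi .
\end{equation}
One solution, defined off the axis, is the Ernst potential
\begin{equation}\label{Ernst}
\mathring\Phi=A+iB=\varpi s^2-2iaM(3c-c^3)+\frac{2Ma^2s^4}{r+iac}.
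\end{equation}
Put $e=d\mathring\Phi/A=\sa+i\bb$ and $\Phi=\mathring\Phi+A\Psi$, with $\Psi=\phi+i\psi=(\phi,\psi)$. The linearized operator of \cite{IK}, multiplied by $q^2$, is
\begin{equation}\label{lin}
P\Psi=q^2\begin{pmatrix}\square\phi+2\bb\cdot d\psi-2(\bb\cdot\bb)\phi+2(\sa\cdot\bb)\psi\\
\square\psi-2\bb\cdot d\phi-(\sa\cdot\sa+\bb\cdot\bb)\psi\end{pmatrix}.
\end{equation}
The Partial Stability Conjecture of \cite{IK} asserts that, for $|a|<M$, the map $\mathring\Phi$ is asymptotically stable under axially symmetric perturbations for which $\psi$ vanishes on the axis.

\subsection{The difficulties}
\begin{enumerate}
\item \emph{Superradiance.} If $\Z\Psi\ne0$, the conserved energy need not be positive. The negative curvature of the target gives a nonnegative potential, but nonnegative potentials can create growing modes on Kerr \cite{Mo}. Moreover, the coupling in \eqref{lin} depends on both $r$ and $\theta$, and no analogue of Whiting's transformation is known.
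\item \emph{Trapping.} The trapped geodesics fill an interval of radii, and some of them cross the axis. The coupling terms are no longer small.
\item \emph{The axis.} The azimuthal mode $m$ of $\psi$ behaves like $s^{\sqrt{m^2+4}}$. Only a few angular derivatives are therefore available in the nonlinear problem.
\end{enumerate}

\subsection{Precise statements}
We use coordinates regular at the future horizon,
\[
dt=dt_{BL}+2Mr\chi_0\Delta^{-1}dr,\qquad d\varphi=d\varphi_{BL}+a\chi_0\Delta^{-1}dr,
\]
where $\chi_0(r)\in[0,1]$ equals $1$ near $r_+$ and is supported sufficiently close to $r_+$. The level sets of $t$ are spacelike. Let $L=\chi_1(r)(\partial_r+\frac r{r-2M}\T)$, where $\chi_1=0$ for $r\le4M$ and $\chi_1=1$ for $r\ge6M$.

The symbols $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ and $\nabla$ refer to the unit sphere. Integrals in $r$ are over $(r_+,\infty)$ unless indicated. Let
\[
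\A=(1-\Delta_{\mathbb S^2}+4s^{-2}\Pi)^{1/2},\qquad \Pi(\phi,\psi)=(0,\psi),
\]
so that $\|\A\Psi\|^2=\|\Psi\|^2+\|\nabla\Psi\|^2+4\|\psi/s\|^2$. We define
\[
\ee[\Psi]=\|rL\Psi\|^2+\|\partial_r\Psi\|^2+\|\T\Psi\|^2+\|\A\Psi\|^2,\qquad
\E_\alpha(t)=\int r^\alpha\ee[\Psi]\,dr .
\]
Up to equivalence, this is the outgoing energy of \cite{IK} with the $\varphi$ derivative included. A solution is \emph{admissible} if it is continuous in $t$ with values in the local energy space given by $\ee$. For an interval $\I$ let
\begin{align*}
\B_\alpha(t_1,t_2)&=\int_{t_1}^{t_2}\!\!\int r^{\alpha-1}\big(\mathbf 1_{r\notin\I}\,\ee[\Psi]+\|\partial_r\Psi\|^2+\|\Psi\|^2\big)\,dr\,dt,\\
\S_\alpha[f]&=\int_{t_1}^{t_2}\!\!\int_{r\notin\I} r^{\alpha-1}f^2\,dr\,dt+\Big(\int_{t_1}^{t_2}\|f\|_{L^2(\I)}\,dt\Big)^2 .
\end{align*}

\begin{theorem}\label{T1}
Let $|a|<M$. There is a compact interval $\I\subset(r_+,\infty)$ such that, for all $\alpha\in(0,2)$ and $t_1\le t_2$, every admissible solution of $P\Psi=F$ satisfies
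\begin{equation}\label{main}
\E_\alpha(t_2)+\B_\alpha(t_1,t_2)\le C(\alpha,a,M)\big(\E_\alpha(t_1)+\S_\alpha[\,\|F\|\,]\big).
\end{equation}
If $\Z\Psi=0$, the weight $\mathbf 1_{r\notin\I}$ in $\B_\alpha$ can be replaced by $(1-r^*/r)^2$, where $r^*$ is the largest root of $r^3-3Mr^2+a^2r+a^2M$.
\end{theorem}

With the last weight, the left side of \eqref{main} is that of the main theorem of \cite{IK} on $\{r\ge r_+\}$.

For the nonlinear problem we write $\Psi=\exp\zeta-1$, with $\zeta=\zeta_1+i\zeta_2$. Let $\Gamma^I$ denote a product of $|I|$ vector fields among $\T,\Z,\partial_r$, and set
\[
\sg_k^2=\sum_{|I|\le k}\ee[\Gamma^I\zeta]+\sum_{|I|\le k-2}\ee[\A\Gamma^I\zeta],\qquad \E^k_\alpha(t)=\int r^\alpha\sg_k^2\,dr .
\]

\begin{theorem}\label{T2}
Let $|a|<M$ and $\gamma\in(1/2,1)$. There are $\varepsilon_0,C>0$ with the following property. Let $\Phi=\mathring\Phi+A(\exp\zeta-1)$ solve \eqref{WM} on some time interval $[0,t_0]$, $t_0>0$, with $\zeta$ continuous in the norm given by $\E_2^{20}$. If $\E_2^{20}(0)\le\varepsilon^2\le\varepsilon_0^2$, then $\Phi$ extends to a solution on $\{t\ge0,\ r\ge r_+\}$, and
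\[
\E^{20}_{1+\gamma}(t)\le C\varepsilon^2,\qquad |\zeta|+|\zeta_2|/s\le C\varepsilon(1+t+r)^{-\gamma}.
\]
\end{theorem}

The hyperbolic distance from $\Phi$ to $\mathring\Phi$ is comparable to $|\zeta|$. The constants do not depend on $t_0$: the local solution only encodes the compatibility conditions on the axis. For example, all small smooth data compactly supported away from the axis generate one, by the classical local theory and finite speed of propagation.

\subsection{Conclusions}
Theorem \ref{T2} gives the stability conjectured in \cite{IK}, and shows that axial symmetry is not needed for it. We make no claim at $|a|=M$, and our constants are not uniform as $|a|\to M$. We also note that \eqref{main} measures the source by a norm, while \cite{IK} uses a bilinear expression in $F$ and $\Psi$.

\subsection{Organization}
Section \ref{S2} contains the identities we use and Section \ref{S3} outlines the argument. Section \ref{S4} excludes real modes. The two theorems are proved in Sections \ref{S5} and \ref{S6}. The appendix contains the explicit bounds on the Ernst potential.

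\section{The main identities}\label{S2}

\subsection{The operator}
We regard $e_r,e_\theta$ as vectors in $\mathbb R^2$. Let $\mathsf J$ be the rotation by $\pi/2$, let $u\wedge v=u_1v_2-u_2v_1$, and let $D=d-\bb\,\mathsf J$. The derivative $D_r$ is always taken in Boyer--Lindquist coordinates. The system \eqref{lin} has the Lagrangian $D\Psi\cdot D\Psi+(\Psi\wedge e)\cdot(\Psi\wedge e)$, see \cite{IK}. Put
\[
\mathbf K=\varpi\T+a\Z,\qquad \Theta=as\T+s^{-1}\Z,\qquad \ell_\pm=D_r\pm\Delta^{-1}\mathbf K .
\]
We study the family $P_\lambda=P-\lambda$, $\lambda\ge0$, and include $\lambda\|\Psi\|^2$ in $\ee$. Then
\begin{equation}\label{Pform}
P_\lambda=D_r\Delta D_r-\Delta^{-1}\mathbf K^2-\Lambda=\ell_\mp\Delta\ell_\pm\mp2r\T-\Lambda,
\end{equation}
where $\Lambda$ is the operator associated with the form
\[
\Lambda[u]=\|D_\theta u\|^2+\|\Theta u\|^2+\|u\wedge e_\theta\|^2+\Delta\|u\wedge e_r\|^2+\lambda\|u\|^2 .
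\]
The operator $P-q^2\square+4s^{-2}\Pi$ has order one and smooth coefficients. Thus the Cauchy problem is well posed in the energy space, by the usual energy method. The singular coefficient does not depend on $t,r,\varphi$, so the multiplier identities below are justified by mollifying in these variables.

Define
\[
\sF=e_r\wedge e_\theta,\qquad \sX=D_re_\theta,\qquad \sY=D_r(xe_r),\qquad \rho=\frac2{r+M}.
\]
The next lemma is proved in the appendix.

\begin{lemma}\label{coef}
For $r\ge r_+$ we have $\sF,\sX,\sY=O(r^{-2})$ and
\begin{equation}\label{c1}
x^2(\sF^2+|\sX|^2+|\sY|^2)\le1.9,\qquad |e_r|\le 2r/\varpi\le\min(2/r,1/M).
\end{equation}
Moreover, for some function $n\ge0$,
\begin{equation}\label{c2}
\frac{\sF^2}{\rho^2}\le\Big(1+\frac\kappa M\Big)s^2,\qquad
\frac{|\sX+ne_\theta|^2}{\rho(\rho+2n)}\le\frac12+\frac{c^2}4,\qquad
\frac{|\sY|^2}{\rho^2}\le\frac32-\frac{c^2}4 .
\end{equation}
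\end{lemma}

Define $\Lambda'$ by $\frac d{dr}\Lambda[u]=2\Re\Lambda[u,D_ru]+\Lambda'[u]$. We have $[D_r,D_\theta]=\sF\mathsf J$, and $\Re(\mathsf Ju\cdot\bar u)=0$ for $u\in\mathbb C^2$. Hence, for every real $\nu$,
\begin{equation}\label{Lp}
\begin{split}
\Lambda'[u]={}&2\Re\langle\sF\mathsf Ju,D_\theta u-\nu\cot\theta\,u\rangle+2\Re\langle u\wedge\sX,u\wedge e_\theta\rangle\\
&+\frac{2\Delta}x\Re\langle u\wedge\sY,u\wedge e_r\rangle+\frac{2\kappa^2}x\|u\wedge e_r\|^2 .
\end{split}
\end{equation}
In particular $|\Lambda'[u]|\lesssim r^{-2}\|u\|\|\A u\|$. Let
\[
\G_\nu^2=\|D_\theta u-\nu\cot\theta\,u\|^2+\|u\wedge e_\theta\|^2+\Delta\|u\wedge e_r\|^2+\lambda\|u\|^2 .
\]
Since $2\kappa\le r$ and $\sqrt\Delta\ge r-r_+$, the last term of \eqref{Lp} is at most $\frac{2\kappa}{x(r-r_+)}\|u\|\G_\nu$. So \eqref{c1} gives
\begin{equation}\label{Lpb}
-\frac{2\sqrt{1.9}}x\,\|u\|\G_\nu\le\Lambda'[u]\le\frac{2\sqrt{1.9}}{r-r_+}\,\|u\|\G_\nu .
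\end{equation}

\subsection{Currents}
Let $\Psi=e^{-i\omega t_{BL}+im\varphi_{BL}}u(r,\theta)$, with $\omega\in\mathbb R$, $m\in\mathbb Z$ and $u$ valued in $\mathbb C^2$. We write $u'=D_ru$ and
\[
K=\varpi\omega-am,\qquad K_+=K(r_+),\qquad W=K^2/\Delta,\qquad w_\pm=u'\mp iKu/\Delta .
\]
The equation $P_\lambda\Psi=F$ becomes
\begin{equation}\label{ode}
(\Delta u')'+(W-\Lambda)u=F .
\end{equation}
We call $u$ \emph{outgoing} if $\int\ee\,dr<\infty$. This means that $\A u$ is square integrable, as are $w_-$ near $r_+$ and $rw_+$ near infinity. In that case
\begin{equation}\label{seq}
(r-r_+)\,\ee\to0\quad\text{along some sequences } r\to r_+\text{ and }r\to\infty .
\end{equation}
Set
\[
N=\|u\|^2,\quad R=\Re\langle u',u\rangle,\quad I_\pm=\Im\langle w_\pm,u\rangle,\quad J=\Delta\Im\langle u',u\rangle=\Delta I_\pm\pm KN .
\]
Then $J'=\Im\langle F,u\rangle$. If $u$ is outgoing and $F\in L^2$, \eqref{seq} shows that
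\begin{equation}\label{flux}
\omega J(\infty)\ge0,\qquad J(r_+)=-K_+N(r_+).
\end{equation}

Given real functions $f,h,g$ of $r$, define
\begin{gather*}
p=(f'+h)\Delta-f\Delta',\qquad z=h-f',\\
Q=f\big(\Delta\|u'\|^2+WN-\Lambda[u]\big)+h\Delta R+gN,\\
Q_\pm=Q\mp2fKJ/\Delta=f\big(\Delta\|w_\pm\|^2-\Lambda[u]\big)+h\Delta R+gN .
\end{gather*}
Differentiating and using \eqref{ode}, we find
\begin{equation}\label{Q}
\begin{split}
Q'={}&p\|u'\|^2+z\Lambda[u]-f\Lambda'[u]+(fW'-zW+g')N\\&+(h'\Delta+2g)R+\Re\langle F,2fu'+hu\rangle,
\end{split}
\end{equation}
and, when $F=0$,
\begin{equation}\label{Qpm}
Q_\pm'=p\|w_\pm\|^2+z\Lambda[u]-f\Lambda'[u]\pm2(hK-fK')I_\pm+(h'\Delta+2g)R+g'N .
\end{equation}

Finally, let $m\ge1$. Integration by parts in $\theta$ gives
\begin{equation}\label{gs}
\Lambda[u]=\G_\nu^2+\int_{\mathbb S^2}\big[(m/s-a\omega s)^2+\nu-\nu^2\cot^2\theta\big]|u|^2 .
\end{equation}
If $0\le a\omega\le m/2$, put $\mu=m-a\omega$ and write $\G=\G_\nu$ with $\nu=\sqrt{m^2-a^2\omega^2}\ge\sqrt3/2$. The bracket then equals $\mu^2+\nu+a^2\omega^2(\cot^2\theta-c^2)$. Thus
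\begin{equation}\label{gs2}
\Lambda[u]\ge\G^2+(\mu^2+\nu)N,\qquad \mu^2+\nu\ge1.116 .
\end{equation}

\section{Main ideas in the proofs}\label{S3}

A real mode with nonzero flux $J$ is superradiant, so $K$ vanishes at a radius $r_0>r_+$. We show with one current that the condition at the horizon forces $R(r_0)\ge0$. Other currents show that this is incompatible with the condition at infinity. The scheme of deriving opposite signs for $R$ at an intermediate radius appears in Hintz's work \cite{H2} on the separated scalar equation on Kerr--de Sitter. Here $\Lambda$ is an unbounded operator which depends on $r$. Our multipliers therefore cannot depend on an angular eigenvalue, and they must absorb $\Lambda'$. For $|m|\ge2$ it turns out that $(r+M)^{-2}\Lambda$ decreases in $r$, and this suffices. For $|m|=1$ we join three currents.

At high frequency we use the fact, exploited in \cite{TT}, that the trapped radius depends only on $m/\omega$. One multiplier then covers all frequencies. Two further ideas are taken from \cite{DRS}: superradiant frequencies are not trapped, and the energy can be bounded by splitting the solution according to its trapped radius. To justify the Fourier transform in $t$, we replace the continuity argument in $a$ of \cite{DRS} by one in $\lambda$. This perturbation has order zero and causes no loss of derivatives.

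In the nonlinear problem, the unknown $\zeta$ removes the term quadratic in first derivatives, as in Nirenberg's classical example. After this change, a single commutation with $\A$ gives enough angular regularity.

\section{Absence of real modes}\label{S4}

\begin{proposition}\label{modes}
Let $\lambda\ge0$, $\omega\in\mathbb R$ and $m\in\mathbb Z$. An outgoing solution of \eqref{ode} with $F=0$ vanishes.
\end{proposition}

By conjugation we assume $\omega\ge0$. The flux $J$ is constant.

\subsection{Zero frequency}
Let $\omega=0$. If $m=0$, integrate $(\Delta R)'=\Delta\|u'\|^2+\Lambda[u]$ and use \eqref{seq}. This gives $u'=0$, so $N$ is constant and integrable, hence zero.

If $m\ne0$ we may assume $m\ge1$, and then $\Lambda[u]\ge\G^2+2N$. Take $f=-x$ and $h=g=0$, so that $p>0$ and $z=1$. By \eqref{Qpm} and \eqref{Lpb}, $Q_-'\ge N/10$. By \eqref{seq}, $Q_-(r_+)\ge0=Q_-(\infty)$. Therefore $u=0$.

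\subsection{Zero flux}
Let $\omega>0$ and $J=0$. We adapt Kato's argument \cite{Ka}. From $KN=-\Delta I_+$ we get $\|u\|\lesssim\|w_+\|$ for large $r$. So $ru$ and $ru'$ are square integrable at infinity.

Let $v=\Delta^{1/4}u$ and let a dot denote $\sqrt\Delta D_r$. Then $\ddot v+(W_1-\Lambda-1)v=0$, where $W_1=W+\frac34+\frac{\kappa^2}{4\Delta}$. For a function $\beta(r)$ put $W_2=W_1+\beta^2-\dot\beta$ and
\[
E=\|\dot v+\beta v\|^2+W_2\|v\|^2-(\Lambda+1)[v].
\]
Since $\sqrt\Delta\,\Lambda'\le Cr^{-1}(\Lambda+1)$, differentiation gives
\[
\dot E+(2\beta-C/r)E\ge(4\beta-C/r)\|\dot v+\beta v\|^2+(\dot W_2-CW_2/r)\|v\|^2 .
\]
Note that $\dot W_1\sim2\omega^2r^2$. For $\beta=j(1-r^{-1/2})$, the right side is nonnegative on $r\ge r_1$, with $r_1$ independent of $j\ge1$. It remains so if, on a sufficiently distant dyadic interval, we let $\beta$ decrease to $r^{-1/2}$ and keep $\beta=r^{-1/2}$ afterwards.

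If $v\ne0$ at some radius larger than $r_1$, then $E>0$ there for large $j$. It follows that $\liminf_{r\to\infty}E>0$, which contradicts $\int^\infty|E|\,dr/r<\infty$. So $u=0$ for $r>r_1$. Off the axis, \eqref{ode} is an elliptic system in $(r,\theta)$ with analytic coefficients. Hence $u=0$.

\subsection{Nonzero flux: the inner region}
It remains to rule out $\omega>0$ and $J\neq0$. By \eqref{flux}, $J>0$ and $K_+<0$. Thus $a>0$, $m\ge1$, $N$ never vanishes, and for some $r_0>r_+$
\begin{equation}\label{super}
K=\omega(r^2-r_0^2),\qquad a\mu=\omega r_0^2,\qquad a\omega\le\frac m2\Big(1-\frac\kappa M\Big).
\end{equation}

\begin{lemma}\label{inner}
We have $R(r_0)\ge0$.
\end{lemma}

\begin{proof}
On $(r_+,r_0]$ let $\xi=r_0-r$, and take $f=-\xi x^{3/2}$, $h=\frac{10}7x^{3/2}$, $g=0$. Then
\[
z=\tfrac37x^{3/2}+\tfrac32\xi x^{1/2},\qquad p\ge\tfrac{17}7x^{3/2}\Delta+\tfrac12\xi x^{5/2}.
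\]
With $\beta=a/r_0\le1$, and since $r\ge a$,
\[
|hK-fK'|=\tfrac17\omega(10r_0-4r)\,\xi x^{3/2}\le\tfrac17\mu\beta(10-4\beta)\,\xi x^{3/2}\le\tfrac67\mu\,\xi x^{3/2}.
\]
We use $|R|,|I_-|\le\|w_-\|\|u\|$, $\Delta\le x^2$ and \eqref{Lpb} to get
\begin{align*}
|h'\Delta R|&\le\tfrac{17}7x^{3/2}\Delta\|w_-\|^2+\tfrac{225}{476}x^{3/2}N,\\
2|(hK-fK')I_-|&\le\tfrac12\xi x^{5/2}\|w_-\|^2+\tfrac{72}{49}\mu^2\xi x^{1/2}N,\\
f\Lambda'[u]&\le\xi x^{1/2}\big(\tfrac32\G^2+\tfrac{19}{15}N\big).
\end{align*}
Now $\frac{225}{476}<\frac37\cdot1.116$, $\frac{72}{49}<\frac32$ and $\frac{19}{15}<\frac32\cdot\frac{\sqrt3}2$. So \eqref{Qpm} and \eqref{gs2} give $Q_-'\ge0$. By \eqref{seq}, $Q_-(r_+)\ge0$. Since $Q_-(r_0)=h\Delta R$, the lemma follows.
\end{proof}

\subsection{The outer current}
For $r\ge r_0$ let $H=(r^2-r_0^2)/\sqrt\Delta$, so that $W=\omega^2H^2$. We have
\[
\Delta^{3/2}H'\ge2r\Delta-x(r^2-r_+^2)=(r-r_+)(x^2+x\kappa+2M\kappa)\ge x\Delta .
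\]
Also $H-(r+M)\to0$ at infinity. Therefore
\begin{equation}\label{H}
H'\ge1,\qquad H\le r+M .
\end{equation}
Let $Q^{\rm out}$ be the current $Q_+$ with
\[
f=\frac{r^2-r_0^2}{(r+M)^2},\qquad h=\frac{2r}{(r+M)^2},\qquad g=\frac{x\Delta}{(r+M)^3}.
\]
Here $hK=fK'$, $h'\Delta+2g=0$, $g'\ge0$ and $z=\rho f$. By \eqref{H}, $p=f\Delta(2H'/H-\rho)\ge0$. So $(Q^{\rm out})'\ge f(\rho\Lambda-\Lambda')[u]$. Since $|Q^{\rm out}|\lesssim\ee$ at infinity, we obtain, for $\bar r\ge r_0$,
\begin{equation}\label{out}
\Lambda'\le\rho\Lambda\ \text{ on }[\bar r,\infty)\quad\Longrightarrow\quad Q^{\rm out}(\bar r)\le0 .
\end{equation}

\subsection{The case $m\ge2$}
Normalize $M=1$ and take $\nu=m$. The bracket in \eqref{gs} is $m^2+m-2ma\omega+a^2\omega^2s^2$. By \eqref{super} it is at least
\begin{equation}\label{budget}
2+4\kappa+(1-\kappa)^2s^2 .
\end{equation}
In \eqref{Lp}, write $\sX=(\sX+ne_\theta)-ne_\theta$ and complete squares. This gives
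\[
\Lambda'[u]\le\rho\,\G_m^2+\rho\int_{\mathbb S^2}\Big[\frac{\sF^2}{\rho^2}+\frac{|\sX+ne_\theta|^2}{\rho(\rho+2n)}+\frac\Delta{x^2}\frac{|\sY|^2}{\rho^2}+\frac{2\kappa^2|e_r|^2}{\rho x}\Big]|u|^2 .
\]
By Lemma \ref{coef}, this bracket is at most
\[
(1+\kappa)s^2+2-\frac{\kappa^2}{x^2}+\kappa^2+\frac{2\kappa^2}x\le2+(1+\kappa)s^2+2\kappa^2 .
\]
The quantity \eqref{budget} exceeds the right side by at least $\kappa-\kappa^2\ge0$. Hence $\Lambda'\le\rho\Lambda$ everywhere. By \eqref{out}, $h\Delta R+gN\le0$ at $r_0$. As $gN>0$, this contradicts Lemma \ref{inner}.

\subsection{The case $m=1$}
Now rescale so that $\omega=1/2$. The equation $K(r_0)=0$ reads $r_0^2+(1-a)^2=1$, so $a\le M\le r_+<r_0\le1$. Put $y=r-1$ and $x_0=r_0-M$. For $y>0$ we have $r-r_\pm\ge y$.

\subsubsection{The interval $[r_0,2]$}
Let $Q_1=\Delta R+gN$, with $g=0$ for $y\le0$ and $g=(y^2+y^3)/3$ for $0\le y\le1$. Since $\Delta\ge x^2-x_0^2$,
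\[
W\le\Big(1+\frac{y_+}2\Big)^2\frac{x-x_0}{x+x_0}\le\Big(1+\frac{y_+}2\Big)^2-\frac{2x_0}{x+x_0},\qquad y_+=\max(y,0).
\]
For $0\le y\le1$,
\[
1.1-(1+y/2)^2+g'-g^2/\Delta\ge\tfrac1{10}-\tfrac13y+\tfrac{11}{36}y^2>0 .
\]
Also $Q_1+iJ=\Delta\langle u'+gu/\Delta,u\rangle$. Hence \eqref{Q} and \eqref{gs2} give
\[
Q_1'\ge\frac{Q_1^2+J^2}{\Delta N}+\frac{2x_0}{x+x_0}N\ge\frac2x\Big(\frac{2x_0}{x+x_0}\Big)^{1/2}(Q_1^2+J^2)^{1/2}.
\]
The inequality $4r_0+3(1-a)\le5$ implies $2-M\ge4x_0$. By Lemma \ref{inner}, $Q_1(r_0)\ge0$. Therefore
\[
\operatorname{arsinh}\frac{Q_1(2)}J\ge2\int_1^4\Big(\frac2{1+\xi}\Big)^{1/2}\frac{d\xi}\xi
=2\sqrt2\log\frac{(\sqrt5-1)(\sqrt2+1)}{(\sqrt5+1)(\sqrt2-1)}>2.26 .
\]
We conclude that
\begin{equation}\label{z1}
2\Delta R+\tfrac43N\ge9.4\,J\quad\text{at }r=2 .
\end{equation}

\subsubsection{The interval $[2,r_2]$}
Let $r_2$ be the larger root of $1.4(r-2)=r-r_0^2/r$. Then $5.6\le y(r_2)\le6$. Let $Q_2$ be the current $Q$ with
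\begin{gather*}
f=1.4(y-1),\qquad h=2,\qquad g=2y-\tfrac23-\int_1^y\eta,\\
\eta(y)=0.55(y-2)^2-0.4(y-2.875)_+ .
\end{gather*}
On $1\le y\le6$ we have $\eta\ge0$. The function $g$ first increases and then decreases, and it decreases on $[5.6,6]$. Its values at $y=1,\ 5.6,\ 6$ are $4/3$, $3.28\ldots$, $1.36\ldots$. So $0\le g\le2y-\frac23$, and $g\le3.3$ at $r_2$.

We have $z=0.6$ and $p\ge0.6y^2+2.8y$. Since $(2-\frac2{3y})^2\le4-\frac{20}{9y}\le0.45y+2.1$, we get $g^2\le\frac34yp$, and
\[
p\|u'\|^2+2gR\ge-\tfrac34yN .
\]
By \eqref{Lpb}, \eqref{gs2} and $(1-1/y)^2\le(y-1)/4$,
\[
z\Lambda[u]-f\Lambda'[u]\ge\Big(0.66-\frac{1.9f^2}{0.6y^2}\Big)N\ge\big(0.66-1.552(y-1)\big)N .
\]
Since $rM\ge2a\ge r_0^2$, we have $H\ge r$. With \eqref{H}, this gives $y+1\le H\le y+2$. By concavity in $H$,
\[
fW'-zW\ge0.7(y-1)H-0.15H^2\ge0.55y^2+0.1y-2-0.4(y-2.875)_+ .
\]
Adding these three bounds and $g'=2-\eta$, we find $Q_2'\ge(0.012-0.002y)N\ge0$. So \eqref{z1} gives $Q_2(r_2)\ge9.4J$.

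\subsubsection{The interval $[r_2,\infty)$}
For $y\ge5.6$, \eqref{Lpb} and \eqref{gs2} give
\[
\Lambda'\le\frac{\sqrt{1.9/1.1}}{y}\,\Lambda\le\frac2{y+2}\,\Lambda\le\rho\Lambda .
\]
Thus $Q^{\rm out}(r_2)\le0$. At $r_2$, the current $r^{-1}(r+M)^2Q^{\rm out}$ has the same $f$ and $h$ as $Q_2$. Its coefficient $g$ is
\[
\frac{x\Delta}{r(r+M)}\ge\frac{y^3}{(y+1)(y+2)}>3.3 .
\]
Consequently
\[
Q_2(r_2)\le\frac{2fK}\Delta J=\frac{H^2}{r_2}J\le\frac{64}7J<9.4\,J .
\]
This contradiction proves Proposition \ref{modes}.

\section{Proof of Theorem \ref{T1}}\label{S5}

From now on $M=1$, and constants may depend on $a$.

\subsection{The horizon and infinity}
The following estimates are versions of those in \cite{DR1,DR2,IK}.

\begin{lemma}\label{ends}
Let $\alpha\in(0,2)$. There are $\delta>0$ and $R_\alpha$ such that, if $\Psi$ is supported in $r\le r_++\delta$, or is defined on $r\ge R_\alpha$ and vanishes at $r=R_\alpha$, then
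\[
\E_\alpha(t_2)+\int_{t_1}^{t_2}\E_{\alpha-1}\,dt\lesssim\E_\alpha(t_1)+\int_{t_1}^{t_2}\!\!\int r^{\alpha-1}\|P_\lambda\Psi\|^2\,dr\,dt .
\]
Outgoing amplitudes with these supports (for $\alpha=1$) satisfy $\int\ee\,dr\lesssim\int\|F\|^2dr$. All constants are independent of $\lambda,\omega,m$.
\end{lemma}

\begin{proof}
Near $r_+$, apply to $P_\lambda-1$ the multiplier $f(\Delta\ell_+-\ell_-)$, with $f=1+C(r-r_+)$. This vector field is regular and timelike, and the potential is positive. So the energy is coercive and the horizon flux is nonnegative. By \eqref{Pform}, the bulk term is
\begin{multline*}
(f\Delta'-C\Delta)\|\ell_-\Psi\|^2+C\|\Delta\ell_+\Psi\|^2+(C-(f\Delta)')(\Lambda+1)[\Psi]\\
+f(1-\Delta)\Lambda'[\Psi]+4rf\Re\langle(\Delta\ell_++\ell_-)\Psi,\T\Psi\rangle .
\end{multline*}
We have $\Delta'(r_+)>0$ and $2q^2\T=\Delta\ell_+-\Delta\ell_--2as\Theta$. Choose $C$ large and then $\delta$ small, independently of $\chi_0$. The first line then controls $\ee$, and absorbs the second line and the added source $-\Psi$.

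For large $r$ put $U=\varpi^{1/2}\Psi$ and $L_\pm=\Delta\varpi^{-1}\ell_\pm$. Then
\[
L_\mp L_\pm U-\Delta\varpi^{-2}\Lambda U=\Delta\varpi^{-3/2}P_\lambda\Psi+O(r^{-3})(|U|+|\Z U|).
\]
Multiply by $-2(r^\alpha L_+U-r^{\alpha-2}L_-U)$ and integrate against $\varpi\Delta^{-1}dr$. Up to errors of relative size $O(r^{-1})$, the energy and bulk densities are
\[
r^\alpha\|L_+U\|^2+r^{\alpha-2}\big(\|L_-U\|^2+\Lambda[U]\big)
\]
and
\[
\alpha r^{\alpha-1}\|L_+U\|^2+(2-\alpha)r^{\alpha-3}\big(\|L_-U\|^2+\Lambda[U]\big).
\]
The term at $R_\alpha$ is $(r^\alpha-r^{\alpha-2})\|L_+U\|^2$ and has the good sign. To control $U$ itself, add a small multiple of
\[
L_+(r^{\alpha-2}\|U\|^2)-(L_+r^{\alpha-2})\|U\|^2=2r^{\alpha-2}\Re\langle L_+U,U\rangle .
\]
The two densities are now comparable to $r^\alpha\ee$ and $r^{\alpha-1}\ee$.

For amplitudes the energy densities do not depend on $t$, and \eqref{seq} disposes of the boundary terms that have no sign.
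\end{proof}

We fix $\I=[r_++\delta/2,2R_1]$, and take $\chi_0$ supported in $r<r_++\delta/4$. For a cutoff $\chi(r)$, the commutator $[P,\chi]\Psi$ involves only $D_r\Psi$ and $\Psi$. So Lemma \ref{ends} controls the region $r\notin\I$ by the source and by $\|D_r\Psi\|^2+\|\Psi\|^2$ on $\I$.

Pairing the equation with $\chi^2\Psi$, we also have, for intervals $U\Subset U'\Subset(r_+,\infty)$,
\begin{equation}\label{ell}
\int_U\ee[\Psi]\,dr\lesssim\int_{U'}\Big(\|P_\lambda\Psi\|^2+\sum_{j+l\le2}\|\T^j\Z^l\Psi\|^2\Big)dr .
\end{equation}

\subsection{The estimate at fixed frequency}
Let $\omega>0$ and $\Omega=\omega+|K_+|$. Negative $\omega$ are treated by conjugation. We have
\[
W'=\frac{2x}{\Delta^2}\big(\omega(r^2-r_+^2)+K_+\big)\big(\omega\,\mathfrak t(r)-K_+\big),\qquad \mathfrak t=\frac{2r\Delta}x-(r^2-r_+^2).
\]
Here $\mathfrak t(r_+)=0$ and $\mathfrak t'=2\Delta/x+2r\kappa^2/x^2\approx r$. So $W$ has a unique minimum $r_t\in[r_+,\infty)$, and $\omega(r_t^2-r_+^2)\approx|K_+|$. With $\sigma=1/r_t-1/r$,
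\begin{equation}\label{trap}
\sigma W'\ge0\ \text{ everywhere},\qquad \sigma W'\gtrsim\Omega^2\sigma^2\ \text{ on }\I .
\end{equation}
If $K_+<0$ then $r_t=r_0$, and if $m=0$ then $r_t=r^*$.

Let $\mathsf w=\sigma^2$ if $r\in\I$ and $K_+\ge0$, and $\mathsf w=1$ otherwise. Write $\|\cdot\|_2$ for the norm of $L^2(dr;L^2(\mathbb S^2))$, and define
\[
\mathbf B=\int\big(\mathsf w\,\ee+\mathbf 1_\I(\|u'\|^2+N)\big)dr,\qquad \mathcal F=(\omega+K_+)\int\Im\langle F,u\rangle\,dr .
\]
We integrate $(\chi\sigma N)'$, where $\chi$ is a cutoff equal to $1$ on $\I$, and use $\sigma'=r^{-2}$. This gives the uncertainty principle
\begin{equation}\label{unc}
(1+|\omega|+|m|+\sqrt\lambda)\,\|u\|_2^2\lesssim\mathbf B .
\end{equation}

\begin{proposition}\label{freq}
Outgoing solutions of \eqref{ode} satisfy
\[
\mathbf B\le C(\|F\|_2^2+|\mathcal F|),\qquad |\mathcal F|\le\mathcal F+C\|F\|_2^2,\qquad \|u\|_2\le C\|F\|_2,
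\]
uniformly in $\omega\ne0$, in $m$, and in $\lambda$ in bounded sets.
\end{proposition}

\begin{proof}
\emph{Step 1: the multiplier.} Let $\widetilde W=W+\Omega^2$ and $f_0=\Omega(\Delta/\widetilde W)^{1/2}$. Take
\[
f=\sigma f_0,\qquad h=f'+fW'/\widetilde W,\qquad g=0 .
\]
Then $p=2\sigma'f_0\Delta$, $z=fW'/\widetilde W$ and $fW'-zW=z\Omega^2$. By \eqref{trap}, $p$ and $z$ are nonnegative. On $\I$ we have $p\gtrsim1$ and $z\gtrsim\sigma^2$.

Next, $f_0\le\min(\sqrt\Delta,\Omega\Delta/|K|)$, and $|\sigma|\lesssim r-r_++|K|/\Omega$ for $r\le2r_+$. Hence $|f|\lesssim r-r_+$ and $|fK|/\Delta\le|\sigma|\Omega$. Let $\partial=(r-r_+)\partial_r$. Since $\omega^2r^2\lesssim\widetilde W$, the first two $\partial$-derivatives of $\log\widetilde W$ are bounded, as are those of $\log\Delta$. Therefore $|h|+|\partial h|\lesssim1$.

It follows that the terms $f\Lambda'$ and $h'\Delta R$ in \eqref{Q} have integrals $O(\|u\|_2\mathbf B^{1/2})$; here we use $R=\Re\langle w_\pm,u\rangle$ near the two ends. The source term is $O(\|F\|_2\mathbf B^{1/2})$. At the ends, $Q=Q_\pm\pm2fKJ/\Delta$, and $Q_\pm\to0$ along the sequences \eqref{seq}. Adding Lemma \ref{ends}, we obtain
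\begin{equation}\label{mor}
\begin{split}
\int_{r\notin\I}\ee+\int_\I(\sigma^2\ee+\|u'\|^2+N)\lesssim{}&\Omega\big(|J(r_+)|+|J(\infty)|\big)\\
&+\|F\|_2^2+(\|F\|_2+\|u\|_2)\mathbf B^{1/2}.
\end{split}
\end{equation}

\emph{Step 2: the fluxes.} If $K_+\ge0$, then \eqref{flux} gives $\Omega(|J(r_+)|+|J(\infty)|)=\mathcal F$.

Let $K_+<0$. Then $\Lambda\ge\mu^2$ and $\Omega\lesssim\mu$. Consider an interval of fixed length, in a fixed compact subset of $(r_+,\infty)$, on which $W\le\mu^2/2$. Pairing \eqref{ode} with $\chi^2u$ bounds the integral of $\ee$ over its middle half by $C(\|F\|_2^2+\|u\|_2^2)$. If $r_0$ is in or near $\I$, this applies to an interval centered at $r_0$, and removes the weight $\sigma^2$ from \eqref{mor}.

Some such interval always exists. If $r_0\ge4$, take $[3,4]$, where $|K|\le a\mu$ and $\Delta\ge3$. If $r_0\le4$, take $[r_0+\delta',r_0+2\delta']$ with $\delta'$ small, where $W\lesssim\delta'\omega^2$. Averaging $J$ there and using $J'=\Im\langle F,u\rangle$, we get
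\[
\Omega\sup|J|\lesssim\|F\|_2^2+\|u\|_2^2+\|F\|_2\mathbf B^{1/2}.
\]
In both cases we have shown
\begin{equation}\label{semi}
\mathbf B\lesssim\|F\|_2^2+\mathbf 1_{K_+\ge0}\,\mathcal F+\|u\|_2^2 .
\end{equation}

\emph{Step 3: the last term.} If $|\omega|+|m|$ is large, \eqref{unc} absorbs $\|u\|_2^2$. For bounded $(\omega,m,\lambda)$, Lemma \ref{ends} and \eqref{ell} give $\int\ee\lesssim\|F\|_2^2+\int_{U'}N$, with $U'$ compact. Suppose that $\int\ee\lesssim\|F\|_2^2$ fails. By Rellich's theorem, a normalized sequence then converges weakly to a nonzero solution with $F=0$. This solution is outgoing by lower semicontinuity, contrary to Proposition \ref{modes}. So $\|u\|_2^2$ can always be dropped from \eqref{semi}.

This proves the first inequality. If $K_+\ge0$ then $\mathcal F\ge0$, and if $K_+<0$ then $|\mathcal F|\lesssim\|F\|_2\mathbf B^{1/2}\lesssim\|F\|_2^2$. This proves the second. The third follows from the first, \eqref{unc}, and $|\mathcal F|\le\Omega\|F\|_2\|u\|_2$.
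\end{proof}

\subsection{Integrability in time}
Let $G_\lambda$ be the forward solution operator of $P_\lambda$. Let $\mathcal D_m$ be the class of sources in the azimuthal mode $m$ which are compactly supported, and smooth in $t$ with values in $L^2$.

\begin{lemma}\label{integ}
If $F\in\mathcal D_m$ and $\lambda\ge0$, then $\Psi=G_\lambda F$ satisfies $\int_{\mathbb R}\E_0\,dt<\infty$.
\end{lemma}

\begin{proof}
Fix $m$, and call $\lambda$ \emph{good} if the conclusion holds for all $F\in\mathcal D_m$. It is enough for this that $G_\lambda\mathcal D_m\subset L^2(dt\,dr;L^2(\mathbb S^2))$. Indeed, all $\T^j\Psi$ are then square integrable, and \eqref{ell} and Lemma \ref{ends} apply.

We first show that large $\lambda$ are good. Let $\mathbf B_T$ be the integral over $t\le T$ of the physical space version of $\mathbf B$, with $r_t=r^*$. It is finite. As in \eqref{unc},
\[
Y_T:=\int_{-\infty}^T\|\Psi\|_2^2\,dt\lesssim\lambda^{-1/2}\mathbf B_T .
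\]
The causal multiplier $\T+a\varpi^{-1}\Z$ has bulk term $O(r^{-3}\Delta\|D_r\Psi\|\|\Z\Psi\|)$. So its energy is at most $C_{F,\lambda}+C_m(Y_T\mathbf B_T)^{1/2}$.

Next use the multiplier $2fD_r+h$, with the functions $f,h$ of Step 1 for $m=0$. They do not depend on $\omega$, they are smooth up to $r_+$, and $f=O(\Delta r^{-2})$, $h=O(\Delta r^{-3})$, $h'=O(r^{-2})$. So the boundary terms are bounded by the energy just estimated. The bulk is given by \eqref{Q}. The part of $W$ containing $m$ contributes $O(|\sigma|(\|\T\Psi\|+\|\Z\Psi\|)\|\Z\Psi\|)$. With Lemma \ref{ends} we get
\[
\mathbf B_T\le C_{F,\lambda}+C_m(Y_T\mathbf B_T)^{1/2}\le C_{F,\lambda}+C_m'\lambda^{-1/4}\mathbf B_T .
\]
For large $\lambda$ this bounds $\mathbf B_T$ uniformly in $T$.

Fix such a value $\lambda_0$. If $\lambda\in[0,\lambda_0]$ is good, the Fourier transform of $\Psi$ is outgoing for almost every $\omega$. By Proposition \ref{freq}, $G_\lambda$ is then bounded on $L^2$, with a bound $C$ independent of $\lambda$. If $|\lambda'-\lambda|\le1/(2C)$, the series $\sum_j(\lambda'-\lambda)^jG_\lambda^{j+1}F$ converges in $L^2$ to $G_{\lambda'}F$. So $\lambda'$ is good, and finitely many steps reach $0$.
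\end{proof}

\subsection{End of the proof}
Let $\lambda=0$. Assume first that $\Psi=G_0F$, where $F$ is a finite sum of elements of the classes $\mathcal D_m$. Set
\[
\mathbf E=\sup_t\int_\I\ee\,dr,\qquad \mathbf S=\iint(1+t^2\mathbf 1_\I)\|F\|^2dr\,dt .
\]
By Plancherel's theorem, $\sum_m\int\mathcal F\,d\omega$ is a constant multiple of $\iint\Re\langle F,(\T+\mathbf K|_{r_+})\Psi\rangle$. So Lemma \ref{integ} and Proposition \ref{freq} give
\begin{equation}\label{Btot}
\overline{\mathbf B}:=\sum_m\int\mathbf B\,d\omega\lesssim\mathbf S+\mathbf S^{1/2}\mathbf E^{1/2}.
\end{equation}

The number $1/r_t$ extends to a continuous function of the direction $(\omega:m)$. A fine smooth partition of unity in this direction gives finite sums $\Psi=\sum\Psi_i$ and $F=\sum F_i$. On the frequency support of $\Psi_i$ we have $\mathsf w\gtrsim1$ outside a short interval $U_i\subset\I$. The symbols of the partition have bounded $\omega$-derivatives if $m\neq0$, and are constant if $m=0$. Thus $\mathbf S[F_i]\lesssim\mathbf S$.

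Choose $\vartheta_i(r)$ constant on $U_i$, and so close to $a/\varpi$ that $\T+\vartheta_i\Z$ is timelike near $\I$. Apply to $\Psi_i$ the multiplier $\chi(r)(\T+\vartheta_i\Z)$, with $\chi=1$ on $\I$. The bulk term vanishes on $U_i$, so its integral is $O(\overline{\mathbf B})$. By Lemma \ref{integ} for $F$ and $\T F$, the local energy of $\Psi_i$ is bounded and tends to zero as $t\to-\infty$. Absorbing the source term, we get $\mathbf E\lesssim\overline{\mathbf B}+\mathbf S$. With \eqref{Btot} and Lemma \ref{ends},
\begin{equation}\label{one}
\sup_t\E_1+\overline{\mathbf B}\lesssim\mathbf S .
\end{equation}
By density this holds for all forward solutions with $\mathbf S<\infty$.

Now take $t_1=0$ and a general solution. By Duhamel's formula we may assume that $F=0$ on $\I$. For large $R_\alpha$, solve the Dirichlet problem on $r\ge R_\alpha$ with source $F$ and with the data cut off to that region. Lemma \ref{ends} estimates this solution. After subtracting a cutoff multiple of it, the data and the source are supported in a fixed bounded range of $r$. A cutoff in $t\in[0,1]$ turns the data into a source. Then \eqref{one} applies, and one more use of Lemma \ref{ends} restores the weight $r^\alpha$. This proves \eqref{main}. The last assertion of the theorem holds because $r_t=r^*$ when $m=0$. \qed

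\section{Proof of Theorem \ref{T2}}\label{S6}

\subsection{Higher order estimates}
In this section $L^p$ and $W^{1,p}$ refer to the sphere, unless an interval is indicated.

\begin{lemma}\label{sph}
For $p\in\{2,4\}$,
\[
\|\zeta\|_{W^{2,p}}+\|s^{-1}\nabla\zeta_2\|_{L^p}+\|s^{-2}\zeta_2\|_{L^p}\lesssim\|\A^2\zeta\|_{L^p}.
\]
Moreover $|\zeta|+|\zeta_2|/s\lesssim\|\A^2\zeta\|$.
\end{lemma}

\begin{proof}
Let $S=s^2+\epsilon$, and let $\psi$ solve $(1-\Delta_{\mathbb S^2}+4/S)\psi=(\A^2\zeta)_2$. Test with $|v|^{p-2}v$, where $v=\psi/S$. Since $\Delta_{\mathbb S^2}S\le4$, the gradient term is at least $-4(1-\frac1p)\|v\|_{L^p}^p$. So $\|v\|_{L^p}\le\frac p4\|\A^2\zeta\|_{L^p}$. Let $\epsilon\to0$ and use the usual $W^{2,p}$ estimate. The other bounds follow by interpolation and Sobolev's inequality on discs of radius $s/2$.
\end{proof}

For $P\zeta=F$, define
\begin{gather*}
\ff_k^2=\sum_{|I|\le k}\|\Gamma^IF\|^2+\sum_{|I|\le k-2}\|\A\Gamma^IF\|^2,\\
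\sh_k^2=\sum_{|I|\le k}\|r\T\Gamma^I\zeta\|^2+\sum_{|I|\le k-2}\|r\T\A\Gamma^I\zeta\|^2 .
\end{gather*}
Fix a compact interval $\I'$ slightly larger than $\I$. With $t$ ranging over $[t_1,t_2]$, let
\begin{align*}
\B^k_\beta&=\iint r^{\beta-1}\big(\mathbf 1_{r\notin\I'}\,\sg_k^2+\sg_{k-2}^2\big)\,dr\,dt,\\
\S^k_\beta&=\S_\beta[\ff_k]+\iint_\I\ff_k^2\,dr\,dt+\sup_t\int r^{\beta-2}\ff_k^2\,dr .
\end{align*}

\begin{proposition}\label{high}
For $2\le k\le20$ and $\beta\in(0,2)$,
\[
\sup_t\E^k_\beta+\B^k_\beta\lesssim\E^k_\beta(t_1)+\S^k_\beta,\qquad
\sup_t\int\sh_k^2\,dr\lesssim\int\sh_k^2(t_1)\,dr+\E_1^k(t_1)+\S^k_1 .
\]
\end{proposition}

\begin{proof}
Apply Theorem \ref{T1} to $\T^j\Z^l\zeta$, $j+l\le k$. By \eqref{ell}, the degeneracy on $\I$ disappears when $j+l\le k-2$. We add radial derivatives by induction on their number.

Away from the horizon, let $\ell$ be the vector field underlying $\ell_+$, and let $\ee_1[v]=\ee[v]+\ee[\T v]+\ee[\Z v]$. By \eqref{Pform},
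\[
\|\Delta\partial_r\ell v-\A^2v\|\lesssim\|Pv\|+r\,\ee_1[v]^{1/2}.
\]
Pair the expression on the left with $r^b\chi^2\partial_r\ell v$, $b\in\mathbb R$, and integrate the $\A^2$ term by parts in $r$. Since $\ell-\partial_r$ is a bounded combination of $\T$ and $\Z$,
\begin{equation}\label{ell2}
\int r^b\chi^2\ee[\partial_rv]\,dr\lesssim\int_{\operatorname{supp}\chi}r^b\big(\ee_1[v]+r^{-2}\|Pv\|^2\big)dr .
\end{equation}
Also $\|[\partial_r^j,P]v\|^2\lesssim r^2\sum_{|I|\le j}\ee[\Gamma^Iv]$. This gives the induction step there, for both the energy and the bulk.

Where $\chi_0=1$ we have $\ell_-=\partial_r-\T-\bb_r\mathsf J$ and $P=\Delta\ell_-^2+(\Delta'+2\mathbf K)\ell_-+2r\T-\Lambda$. Hence $(P+j\Delta'\ell_-)\partial_r^jv=\partial_r^jPv$, up to terms controlled by the induction hypothesis. In the proof of Lemma \ref{ends}, the new term adds $2jf\Delta'\|\ell_-\partial_r^jv\|^2$ to the bulk, together with a cross term which is absorbed for large $C$. This gives the induction step near the horizon.

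It remains to commute with $\A$. The equation gives, on each sphere and for $p=2,4$,
\begin{equation}\label{A2}
\|\A^2\Gamma^I\zeta\|_{L^p}\lesssim\|\Gamma^IF\|_{L^p}+r^2\!\!\sum_{|I'|\le|I|+2}\!\!\|\Gamma^{I'}\zeta\|_{L^p}+\sum_{|I'|\le|I|}\|\nabla\Gamma^{I'}\zeta\|_{L^p}.
\end{equation}
This suffices for bounded $r$. For large $r$, let $P^S$ be the operator \eqref{lin} with $a=0$. It commutes with $\A$. The difference $P-P^S$ consists of terms $O(1)\Gamma^I$ with $|I|\le2$, and $O(r^{-2})s\partial_\theta$. The coefficients are smooth, and those which send $\zeta_1$ to the second component vanish on the axis. So \eqref{A2} gives, for $|I|\le k-2$,
\[
\|\A\Gamma^IP^S\zeta\|\lesssim\ff_k+\sum_{|I'|\le k}\|\A\Gamma^{I'}\zeta\| .
\]
The right side is already controlled. We conclude by applying Lemma \ref{ends} and \eqref{ell2}, for $P^S$, to $\A\zeta$ and its derivatives, cut off to large $r$.

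For the last estimate, use the multiplier $\T$ at large $r$ on $\T^j\Z^l\zeta$ and $\A\T^j\Z^l\zeta$. Radial derivatives are recovered from $r\partial_r=rL+O(r)\T$.
\end{proof}

\subsection{The nonlinear terms}
We use complex notation again. Write $q^{-2}P=\square-2i\bb\cdot d+\mathcal U$, where
\[
\mathcal U\Psi=-2\bb\cdot(\Psi\wedge e)-i(\sa\cdot\sa+\bb\cdot\bb)\psi .
\]
With $\Xi=d\Psi-i\Psi\wedge e$ we have $d\Phi=A((1+\phi)e+\Xi)$. Equation \eqref{WM} becomes $q^{-2}P\Psi=\Xi\cdot\Xi/(1+\phi)$, which is the system of \cite[Section 2]{IK}. Substituting $\Psi=\exp\zeta-1$ and $\mathsf n=\exp(-\zeta)\,\Psi\wedge e$, we get $P\zeta=F$ with
\begin{equation}\label{NL}
q^{-2}F=i\tan\zeta_2\;d\zeta\cdot d\zeta-(1+i\tan\zeta_2)\,\mathsf n\cdot(2i\,d\zeta+\mathsf n)+\mathcal U\zeta-\exp(-\zeta)\,\mathcal U\Psi .
\end{equation}

\begin{lemma}\label{prod}
On any sphere where $r^{1/2}\sg_{13}$ is sufficiently small, and for $2\le k\le20$,
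\[
\ff_k\lesssim(r^{1/2}\sg_{13}+\sh_{12})\,\sg_k+\sg_{12}\,\sh_k .
\]
\end{lemma}

\begin{proof}
Let $\mathbf g$ stand for any of $\zeta$, $\nabla\zeta$, $\zeta_2/s$, $\zeta_2\nabla s/s$, $\Gamma\zeta$, $rL\zeta$, and let $\mathbf h=r\T\zeta$. By \eqref{Pform}, $q^2d\zeta\cdot d\zeta$ has no term $\mathbf h\mathbf h$. So $F$ is a sum of terms
\[
\mathbf g\mathbf g,\qquad \zeta\mathbf h,\qquad \zeta\mathbf g\mathbf h,
\]
with coefficients that are smooth in $\zeta$, $r$ and on the sphere, uniformly in $r$. Each term contains an undifferentiated factor $\zeta_2$, possibly within $\zeta_2/s$ or $\zeta_2\nabla s/s$, or a coefficient $O(s)$. By Lemma \ref{sph}, dividing that factor by $s$ obeys the same bounds as differentiating it. This persists after applying $\Gamma^I$. It is thus enough to estimate $\Gamma^IF$ in $L^2$ for $|I|\le k$, and in $H^1$ for $|I|\le k-2$.

We have $\|\Gamma^I\mathbf g\|\lesssim\sg_{|I|}$ and $\|\Gamma^I\mathbf g\|_{H^1}\lesssim\sg_{|I|+2}$. Let $|I|\le10$. Sobolev's inequality gives $\|\Gamma^IF\|_{L^4}\lesssim r\sg_{12}^2$, so \eqref{A2} and Lemma \ref{sph} give
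\begin{equation}\label{W14}
\|\Gamma^I\mathbf g\|_{W^{1,4}}\lesssim r^2\sg_{13}.
\end{equation}
By interpolation, $\|\Gamma^I\mathbf g\|_{W^{1,p}}\lesssim r^{1/2}\sg_{13}$ with $p=16/7$. For $|I|,|I'|\le10$ we also have
\[
\|\Gamma^I\zeta\|_{W^{1,4}}\lesssim\sg_{12},\qquad \|\Gamma^I\zeta\,\Gamma^{I'}\mathbf h\|_{W^{1,4}}\lesssim r\sg_{13}^2 .
\]

Functions in $W^{1,p}$, $p>2$, act boundedly by multiplication on $L^2$ and on $H^1$. In the Leibniz expansion at most one factor carries more than $10$ derivatives. So the preceding bounds cover every term except one: $\Gamma^I\zeta\,\Gamma^{I'}\mathbf h$ times such a multiplier, with $|I|>10$. For it we use
\[
\|vw\|\lesssim\|v\|_{H^1}\|w\|_{H^1},\qquad \|vw\|_{H^1}\lesssim\|v\|_{H^2}\|w\|_{H^1},
\]
which give $\sg_k\sh_{12}$.
\end{proof}

\subsection{The bootstrap}
Let $\alpha=1+\gamma$, and suppose that on $[0,T]$
\begin{equation}\label{boot}
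\E^{20}_\alpha+\int\sh_{20}^2\,dr\le\varepsilon,\qquad \int_0^T\|\sg_{14}\|_{L^2(\I')}\,dt\le\varepsilon^{1/2}.
\end{equation}
Sobolev's inequality in $r$ gives $\sup_rr^b\sg_j^2\lesssim\E_b^{j+1}$, and similarly for $\sh_j$. In particular $r^{1/2}\sg_{13}+\sh_{12}\lesssim\varepsilon^{1/2}$.

Let $16\le k\le20$ and $0<\beta\le\alpha$. We apply Lemma \ref{prod}. Outside $\I'$, its first term contributes $O(\varepsilon\B^k_\beta)$ to $\iint r^{\beta-1}\ff_k^2$. The second contributes at most
\[
\Big(\sup_t\int\sh_k^2\,dr\Big)\int\sup_r\big(r^{\beta-1}\sg_{12}^2\big)\,dt\lesssim\varepsilon\B_\beta^k .
\]
On $\I'$ we have $\ff_k\lesssim\|\sg_{14}\|_{L^2(\I')}\sg_k$, and we use the second bound in \eqref{boot}. Finally, $\ff_k\lesssim\varepsilon^{1/2}r\sg_k$ everywhere. Altogether $\S^k_\beta\lesssim\varepsilon(\sup_t\E^k_\beta+\B^k_\beta)$. By Proposition \ref{high}, for $0\le t_1\le t_2\le T$,
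\begin{equation}\label{hier}
\E^k_\beta(t_2)+\int_{t_1}^{t_2}\E^{k-2}_{\beta-1}\,dt\lesssim\E^k_\beta(t_1),\qquad \int\sh_{20}^2\,dr\lesssim\varepsilon^2 .
\end{equation}
Only finitely many values of $\beta$ will be used.

We now run the hierarchy of \cite{DR2,IK,St}. The cases $(k,\beta)=(20,\alpha)$ and $(18,\gamma)$ give
\[
\E^{20}_\alpha\lesssim\varepsilon^2,\qquad \E^{18}_{\gamma}\lesssim\varepsilon^2(1+t)^{-1}.
\]
By H\"older's inequality, $\E^{18}_{2-\gamma}\lesssim\varepsilon^2(1+t)^{1-2\gamma}$. The cases $(18,2-\gamma)$ and $(16,1-\gamma)$ then give
\[
\E^{16}_{1-\gamma}(t)+\int_t^T\|\sg_{14}\|_{L^2(\I')}^2\,dt'\lesssim\varepsilon^2(1+t)^{-2\gamma}.
\]
Since $2\gamma>1$, the Cauchy--Schwarz inequality on dyadic intervals bounds the time integral in \eqref{boot} by $C\varepsilon$. Both assumptions in \eqref{boot} are thus improved.

It remains to continue the solution past $T$. Consider the functions on $[0,T+\tau]$, with $\tau\approx\min(1,T)$, which equal $\zeta$ for $t\le T$ and for which
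\[
\sup_t\Big(\E^{20}_\alpha+\int\sh_{20}^2\,dr+\sup_r r^{-3}\sum_{|I|\le10}\|\Gamma^I\mathbf g\|^2_{W^{1,4}}\Big)\le C\varepsilon^2 .
\]
This set is nonempty, by \eqref{W14} and a higher order reflection in $t$. The product estimates of Lemma \ref{prod} hold on it, also for differences, with the last term replacing \eqref{W14}. By Proposition \ref{high} and \eqref{A2}, the Picard map for \eqref{NL} is a contraction of this set when $\varepsilon$ is small. So the solution is global.

The bounds on $\E^{20}_\alpha$ and $\E^{16}_{1-\gamma}$ give $\sg_2\lesssim\varepsilon(1+t+r)^{-\gamma}$, and Lemma \ref{sph} gives the pointwise estimate. \qed

\appendix
\section{Explicit bounds for the Ernst potential}

We prove Lemma \ref{coef}. By scaling, we set $r=1$ at the point considered. Put
\[
\tau=a^2,\quad v=\tau s^2,\quad d=1-\tau,\quad \mathsf p=1+iac,\quad k=Md+2\tau .
\]
Then $\varpi=1+\tau$, $x=1-M$, $q^2=\varpi-v$, $\Sigma^2=\varpi^2-v\Delta$, and
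\[
a\le M\le\varpi/2,\qquad 0\le\Delta=\varpi-2M\le(1-a)^2 .
\]

\subsection{Formulas}
In complex notation, $D_\mu e_\nu=A^{-1}\partial_\mu\partial_\nu\mathring\Phi-e_\mu e_\nu$. We differentiate \eqref{Ernst} and rotate each resulting vector by the unit number $\mathsf p/\bar{\mathsf p}$. This gives
\begin{align*}
e_r&=2\Sigma^{-2}(d+vx+2iac),\\
e_\theta&=2s^{-1}\Sigma^{-2}\big[c(\varpi d+v\Delta)+ia\big(2\varpi c^2+M(3+\tau)s^2\big)\big],\\
\sF&=4aMs\,\Sigma^{-4}\big[3d\varpi+v\big((3+\tau)x-2d\big)\big],\\
\sX&=4aMs\,\Sigma^{-4}\big[acd(3+\tau)-iZ\big],\qquad Z=3+\tau^2+v(2-3M+M\tau),\\
\sY&=2\Sigma^{-4}\big[k\mathsf p^2q^2+Mv\big(2(1+x)\mathsf p^2+2x\varpi\bar{\mathsf p}+(4x-\varpi)q^2-2M^2v\big)\big].
\end{align*}
The last three are $O(M)$, which is the bound $O(r^{-2})$ before scaling.

Let $k_0=\frac12(1-\tau^2)+2\tau\ge k$ and $\eta=\tau(1.54-3\tau)_+/\varpi$. We use the following upper bounds for functions of the single variable $a\in[0,1]$. The table also gives the approximate position of each maximum.
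\[
\begin{array}{l|l|l||l|l|l}
\text{function}&\text{bound}&a&\text{function}&\text{bound}&a\\\hline
\tau(1-a)^2\varpi^{-2}&0.043&0.41& a(1-a)(3+2\tau)\varpi^{-2}&0.6&0.39\\
(1-a)^2(2.15\,\tau\varpi^{-2}-\frac14)&0.03&0.57& ad^2&0.3&0.45\\
\tau d(3+\tau)\varpi^{-3}&0.316&0.54&\eta&0.16&0.48\\
ad(3+\tau)\varpi^{-2}&0.8&0.44&\frac12(3+\tau)k_0\varpi^{-2}&1.08&0.73\\
ad\,\varpi^{-3}&0.218&0.36&\frac12(3+\tau)(k_0+\eta)\varpi^{-2}&1.18&0.53\\
a(3+2\tau)\varpi^{-4}&0.74&0.42&&&
\end{array}
\]
We have $(1-y)^{-2}\le1+2.15y$ for $0\le y\le0.043$, and $1+M\le\frac12(3+\tau)(1-\Delta/4)$. So the first two entries in the left column give
\begin{equation}\label{Sig}
\Sigma^2\ge0.957\,\varpi^2,\qquad \frac1{\Sigma^4}\le\frac{1.092}{\varpi^4},\qquad \frac{1+M}{\Sigma^4}\le1.03\,\frac{3+\tau}{2\varpi^4}.
\end{equation}

\subsection{The bounds for $e_r$ and $\sF$}
We have
\[
|d+vx+2iac|^2=\varpi^2-v(4-2xd-vx^2)\le\varpi^2-2v\Delta\le\Sigma^4/\varpi^2 .
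\]
So $|e_r|\le2/\varpi$.

Since $(3+\tau)x-2d\le(1-a)^3$, the bracket in $\sF$ lies in $[0,\frac{49}{16}d\varpi]$. With $Mx\le\frac14$, this gives $x|\sF|\le\frac{49}{16}\cdot1.092\cdot0.218<0.73$. By \eqref{Sig} and $M\le\varpi/2$,
\[
\frac{|\sF|}{\rho s}\le3.155\,\frac{aMd(3+\tau)}{\varpi^3}\le\min\Big(\frac Ma,\ 1.262\Big).
\]
The square of the right side is at most $1+\kappa/M$. To see this, use the first entry of the minimum if $\kappa\le0.6M$, and the second otherwise.

\subsection{The bounds for $\sY$}
Apply the triangle inequality and $2q\le1+q^2$, and consider the two signs of $(4x-\varpi)q^2-2M^2v$. The modulus of the bracket in $\sY$ is then at most $\max_\pm(k\varpi^2+l_\pm\varpi v+m_\pm v^2)$, where
\begin{align*}
l_+&=7M-8M^2-\tau(4-2M+M^2),& m_+&=-7Mx-2M^3+\tau(2-Mx),\\
l_-&=M-\tau(2-M)^2,& m_-&=-x\big(M+2M^2-\tau(2-M)\big).
\end{align*}
Since $\tau\le M^2$, we have $m_\pm\le0$. Also $l_+\le1.54-3\tau$. The function $l_-$ increases with $M$, so $l_-\le\frac14d(2-5\tau+\tau^2)\le(\frac12-\tau)_+$. Hence
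\[
|\sY|\le2\varpi^2\Sigma^{-4}(k+s^2\eta).
\]
By \eqref{Sig}, $|\sY|/\rho\le1.03(1.08c^2+1.18s^2)$. By convexity, its square is at most $\frac54c^2+\frac32s^2$, as claimed in \eqref{c2}.

Next, $x(M+0.16)\le0.3364$, and
\[
\tau\big(x(2-M)-0.76\big)\le M^2(1.24-3M+M^2)_+\le0.04 .
\]
So $x(k+0.16)\le0.38\,\varpi^2$, and $x|\sY|\le2\cdot1.092\cdot0.38<0.83$.

\subsection{The bounds for $\sX$}
The function $Z^2+(\tau-v)d^2(3+\tau)^2$ is convex in $v\in[0,\tau]$. At $v=0$ it is at most $9+9\tau$, and at $v=\tau$ we have $0\le Z\le3+2\tau$. So it is at most $(3+2\tau)^2$, and $x|\sX|\le1.092\cdot0.74<0.81$. Since $0.73^2+0.81^2+0.83^2<1.9$, this completes \eqref{c1}.

Finally, take $n=2Ms^2/\Sigma^2$. Then
\[
\sX+ne_\theta=4Ms\,\Sigma^{-4}\big[cH_1-ia(c^2d^2+s^2H_2)\big],
\]
where
\[
H_1=d(1+4\tau+\tau^2)+v\Delta,\qquad H_2=3+2\tau+\tau^2-M(3+4\tau-\tau^2).
\]
We have $0\le H_1\le1.043\,\varpi^2+\frac1{16}\le1.16\,\Sigma^2$. Evaluating $H_2$ at $M=\varpi/2$ and $M=a$ gives $0\le H_2\le(1-a)(3+2\tau)$, so $aH_2\le0.63\,\Sigma^2$. Since $\Sigma^2\ge\varpi+2M\tau\ge\max(1,2M\varpi)$, we also have $ad^2\le0.3\,\Sigma^2$ and $\beta:=2M(1+M)/\Sigma^2\le\frac32$. Therefore
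\[
\frac{|\sX+ne_\theta|^2}{\rho(\rho+2n)}=\frac{\beta^2s^2}{1+\beta s^2}\cdot\frac{c^2H_1^2+a^2(c^2d^2+s^2H_2)^2}{\Sigma^4}\le\frac{9s^2(1.44c^2+0.4s^2)}{4+6s^2}.
\]
The right side is at most $\frac12+\frac14c^2$, because $7.86s^4-9.46s^2+3>0$. This completes \eqref{c2}. \qed

\end{document}
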